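\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\sep}{\operatorname{Sep}}
\newcommand{\mcg}{\operatorname{MCG}}
\newcommand{\Wit}{\operatorname{Wit}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\diam}{\operatorname{diam}}

\title{The asymptotic dimension of graphs of multicurves}
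\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that removing witnesses from a hierarchical graph of multicurves never raises its asymptotic dimension. We deduce that on a surface of genus $g\le 2$ with $b$ boundary components, every such graph has asymptotic dimension exactly $3g-3+b$, and that in higher genus the dimension lies between $3g-3+b$ and $4g-5+b$. This applies to the separating curve graph and the pants graph, and hence to the Weil--Petersson metric on Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,b}$ be a compact, connected, orientable surface of genus $g$ with $b$ boundary components, and suppose $\xi(S)=3g-3+b$ is positive. Many spaces attached to $S$ are modelled by graphs whose vertices are multicurves. Examples are the curve graph $\C(S)$, the separating curve graph $\sep(S)$, and the pants graph $\PP(S)$, which Brock showed is quasi-isometric to Teichm\"uller space with the Weil--Petersson metric \cite{Brock}. All three belong to the class of \emph{hierarchical} graphs of multicurves. Vokes proved that a graph in this class is determined up to quasi-isometry by its \emph{witnesses}, the subsurfaces that meet every vertex \cite{Vokes}.

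Several invariants can be read directly from the witnesses. The geometric rank is the largest number of pairwise disjoint witnesses. Russell and Vokes used the pattern of disjoint witnesses to decide whether a graph is hyperbolic, relatively hyperbolic or thick, first for $\sep(S)$ \cite{RV1} and then in general \cite{RV2}.

Gromov's asymptotic dimension is less well understood. It is finite for the curve graph by Bell and Fujiwara \cite{BF}, and for the pants graph by Bestvina, Bromberg and Fujiwara \cite{BBF}. For the curve graph, which has only one witness, Bestvina and Bromberg proved the upper bound $4g-3+b$, improved to $4g-4$ when $b=0$ \cite{BB}; see also \cite{BBR}. Gabai's work on the boundary gives a linear lower bound \cite{Gabai}. When there are many witnesses, the method of Behrstock, Hagen and Sisto adds a contribution for each level of nesting, and so gives bounds that are quadratic in $\xi(S)$ \cite{BHS17}. Fujiwara and Schleimer obtained quadratic bounds for arc graphs and asked how tight they are \cite{FS}.

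We show that the growth is linear for every hierarchical graph, and we compute the dimension in genus at most two.

\begin{theorem}\label{thm:main}
Let $\G(S)$ be a hierarchical graph of multicurves on $S=S_{g,b}$.
\begin{enumerate}
\item If $g\le 2$, then $\asdim\G(S)=3g-3+b$.
\item If $g\ge 3$, then $3g-3+b\le\asdim\G(S)\le 4g-5+b$.
\end{enumerate}
In particular, these conclusions hold for $\sep(S)$ whenever it is non-empty, and for the Teichm\"uller space of $S$ with the Weil--Petersson metric.
\end{theorem}

For example, $\sep(S_{2,1})$ is hyperbolic and $\PP(S_{2,1})$ is thick, but both have asymptotic dimension $4$. For $g\ge3$ our bounds differ by $g-2$, and we do not determine the exact value.

The main step is a comparison between different graphs on the same surface.

\begin{theorem}\label{thm:mono}
If $\G(S)$ and $\G'(S)$ are hierarchical graphs of multicurves and every witness for $\G'(S)$ is a witness for $\G(S)$, then $\asdim\G'(S)\le\asdim\G(S)$. In particular,
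\[\asdim\C(S)\le\asdim\G(S)\le\asdim\PP(S).\]
\end{theorem}

Removing witnesses amounts to coning off factors of product regions. One expects a cone to add a dimension, and the number of rounds of coning is large. We show that no round adds anything. To do so, we replace covers by linear operators that fill small cycles by small chains. These operators define a \emph{filling dimension}, which agrees with the asymptotic dimension for our graphs. It can be followed through each round of coning, starting from the mapping class group, where it is bounded by the virtual cohomological dimension. One further dimension is saved when $g\ge2$ and $b\geq 1$, because the fibers of the map that caps a boundary component are one-dimensional.

Filling dimension is a version of Margolis's coarse cohomological dimension \cite{Margolis} with bounds on norms. The passage from bounded integral cochains to covers is due to Dranishnikov \cite{Dra}. The intermediate spaces in the coning process are the factored spaces of \cite{BHS17}, and we organize the rounds using the coloring of \cite{BBF}. Our use of the capping map draws on \cite{KLS,LMS}; the same map is used to prove thickness in \cite{BM,RV1}.

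Section~\ref{sec:prelim} collects background. Section~\ref{sec:fill} compares filling dimension with asymptotic dimension, and Section~\ref{sec:remove} proves Theorem~\ref{thm:mono}. We study the capping map in Section~\ref{sec:cap} and prove Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We allow distinct points of a metric space to be at distance zero, and write $\N_r(A)$ for the closed $r$-neighborhood of $A$. A space $X$ has $\asdim X\le n$ if, for every $L$, it has a uniformly bounded cover of multiplicity at most $n+1$ such that each $L$-ball lies in some member. Equivalently, for every $R$, it can be partitioned into $n+1$ sets, each the union of a uniformly bounded, $R$-separated family. Asymptotic dimension is invariant under coarse equivalence; see \cite{BD08}.

\subsection{Subsurface projections}

A \emph{domain} is an isotopy class of connected essential subsurfaces of $S$ other than a pair of pants. We include $S$ and the annuli about curves. We write $\partial U$ for the boundary curves of $U$ that are not in $\partial S$, or for the core curve if $U$ is an annulus. We write $U\sqsubset V$ if $U\ne V$, $U$ lies in $V$, and $U$ is not an annulus about a boundary curve of $V$. This implies $\xi(U)<\xi(V)$. Two distinct domains \emph{overlap} if they are neither nested nor disjoint.

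Let $\M$ be the set of complete clean markings of $S$. For $x,y\in\M$, set $d_U(x,y)=\diam_{\C(U)}(\pi_U(x)\cup\pi_U(y))$, where $\pi_U$ is subsurface projection \cite{MM2}. If $V$ overlaps $U$ or $U\sqsubset V$, define $d_V(x,\partial U)$ in the same way. These functions obey the triangle inequality.

There is $E\geq1$, depending only on $S$, such that each $\C(U)$ is $E$-hyperbolic \cite{MM1}, each $\pi_U(x)$ has diameter at most $E$, and the following hold for all $x,y\in\M$.
\begin{itemize}
\item[(P1)] If $U$ and $V$ overlap, then $\min\{d_U(x,\partial V),d_V(x,\partial U)\}\le E$ \cite{Beh}.
\item[(P2)] If $U\sqsubset V$ and $d_U(x,y)>E$, then $d_V(x,\partial U)\le d_V(x,y)+E$. This follows from the bounded geodesic image theorem \cite{MM2}.
\item[(P3)] For $U\ne S$ and each vertex $c\in\C(U)$, there is a marking $[x,c]$ with $d_U([x,c],c)\le E$, with $d_V([x,c],x)\le E$ if $V$ is disjoint from $U$, and with $d_V([x,c],\partial U)\le E$ if $V$ overlaps $U$ or $U\sqsubset V$ \cite[Section 3]{BKMM}.
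\item[(P4)] There is a sequence of markings $x=z_0,\dots,z_l=y$ with $d_V(z_i,z_{i+1})\le E$ and $d_V(x,z_i)\le d_V(x,y)+E$ for all $i$ and all $V$. One can take a hierarchy path \cite[Theorem 4.4]{BHS19}.
\item[(P5)] For every $r$ there is $N(r)$, independent of $x$ and $y$, such that among any $N(r)$ domains $U$ with $d_U(x,y)>E$, one satisfies $U\sqsubset V$ for some $V$ with $d_V(x,y)>r$ \cite[Lemma 2.5]{BHS19}.
\end{itemize}
We also use the following result.
\begin{itemize}
\item[(P6)] The domains can be partitioned into finitely many \emph{colors}, each preserved by a finite index subgroup of $\mcg(S)$, so that distinct domains of the same color overlap \cite[Proposition 5.8]{BBF}.
\end{itemize}

\begin{definition}[Witness metric]
A \emph{witness set} is a set $\X$ of domains that contains $S$, and contains $V$ whenever $U\sqsubset V$ for some $U\in\X$. It need not be invariant under $\mcg(S)$. Let $\M_\X$ be the set $\M$ with the metric $d_\X(x,y)=\sup_{W\in\X}d_W(x,y)$ for $x\ne y$.
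\end{definition}

When $\X$ consists of all domains, the distance formula of \cite{MM2} shows that $\M_\X$ is coarsely equivalent to $\mcg(S)$.

\subsection{Hierarchical graphs}

A \emph{witness} for a graph of multicurves $\G(S)$ is a domain to which every vertex has non-empty projection. The witnesses form a witness set, $\Wit(\G)$. Following \cite{RV1}, the graph is \emph{hierarchical} if it is connected, $\mcg(S)$ acts on it in the natural way, adjacent vertices have uniformly bounded intersection number, and no witness is an annulus. The only witness for $\C(S)$ is $S$, while every non-annular domain is a witness for $\PP(S)$.

\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.2]{Vokes}}]\label{thm:vokes}
A hierarchical graph is a hierarchically hyperbolic space. For every sufficiently large $\sigma$, the distance between vertices $v$ and $w$ agrees, up to uniform multiplicative and additive error, with the sum of those terms $d_W(v,w)$, $W\in\Wit(\G)$, that are at least $\sigma$.
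\end{theorem}

A \emph{geodesic combing} of a metric space $X$ consists of a base point $o$, a constant $\kappa\geq1$, and maps $\gamma_t\colon X\to X$ for integers $t\ge0$. We require that $t\mapsto\gamma_t(x)$ follows a geodesic from $o$ to $x$ at unit speed and then stops, and that every $\gamma_t$ is $\kappa$-Lipschitz.

\begin{lemma}\label{lem:graphs}
Let $\G(S)$ be hierarchical. Then $\G(S)$ is coarsely equivalent to $\M_{\Wit(\G)}$, has finite asymptotic dimension, and is quasi-isometric to a space with a geodesic combing.
\end{lemma}

\begin{proof}
There are finitely many orbits of markings and of multicurves. We can therefore assign to each marking a vertex of $\G(S)$ that it intersects a bounded number of times, with coarsely dense image. This changes projections to witnesses by a bounded amount. By Theorem~\ref{thm:vokes}, a bound on distance in $\G(S)$ bounds all witness projections. The converse follows by taking $\sigma$ larger than the bound on the projections. This proves the first statement.

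For the witnesses of each color, Bestvina, Bromberg and Fujiwara construct a quasi-tree of curve graphs. It has finite asymptotic dimension, and its distance is comparable to the sum of the large projections to those witnesses \cite[Theorems 4.13 and 4.24]{BBF}. By Theorem~\ref{thm:vokes}, the orbit maps of the color-preserving subgroup give a quasi-isometric embedding of $\G(S)$ into the finite product of these spaces.

Finally, every hierarchically hyperbolic space is quasi-isometric to an injective metric space \cite[Theorem A, Proposition 1.1]{HHP}. Such a space has a conical geodesic bicombing \cite[Proposition 3.8]{Lang}. Parametrizing its geodesics from $o$ by arc length gives a geodesic combing with $\kappa=3$.
\end{proof}

\section{Filling Dimension}\label{sec:fill}

A \emph{$k$-simplex} of a metric space $X$ is a tuple $\sigma=(x_0,\dots,x_k)$ of points, and its \emph{size} is its diameter. Let $C_k(X)$ be the free abelian group on the $k$-simplices, modulo those with two equal consecutive entries. It carries the usual boundary map and the $\ell^1$-norm. Let $C^r(X)$ be the subcomplex spanned by simplices of size at most $r$. A homomorphism $T$ between chain groups is \emph{$K$-bounded} if, for each simplex $\sigma$ in its domain, $\|T\sigma\|\le K$ and every vertex of $T\sigma$ is within $K$ of the first vertex $x_0$ of $\sigma$. It is \emph{bounded} if it is $K$-bounded for some $K$.

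We use two standard constructions. A reduced cycle $z$ is the boundary of its cone $x*z$ from any point $x$. For maps $f,g$ out of $X$, the \emph{prism} from $f$ to $g$ is
\[P(x_0,\dots,x_k)=\sum_i(-1)^i(fx_0,\dots,fx_i,gx_i,\dots,gx_k).\]
It satisfies $\partial P+P\partial=g-f$, and it vanishes on simplices where $f=g$.

\begin{definition}[Filling dimension]
Let $n\ge1$, and let $D$ be a subcomplex of $C(X)$ spanned by simplices. An \emph{$n$-filling} on $D$ is a homomorphism $p\colon D_n\to C_n(X)$ with $\partial p=\partial$ on $D_n$ and $p\partial=0$ on $D_{n+1}$. We write $\fd X\le n$ if $C^r(X)$ has a bounded $n$-filling for every $r$.
\end{definition}

Given a $K$-bounded $n$-filling $p$ on $C^r(X)$, we always assume $K\ge r$, and we set $h\sigma=x_0*(\sigma-p\sigma)$. Then $h$ is $(K+1)$-bounded, its values have size at most $2K$, and
\begin{equation}\label{eq:h}
\partial h=1-p\ \text{ on }C^r_n(X),\qquad \partial h\partial=\partial\ \text{ on }C^r_{n+1}(X).
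\end{equation}

\begin{lemma}\label{lem:transport}
Let $Q\colon C^r(X)\to C(X)$ be a bounded chain map, defined in degrees less than $n$, that sends vertices to vertices. Suppose $p'\colon C_n^r(X)\to C_n(X)$ is bounded, with $\partial p'=Q\partial$ and $p'\partial=0$. Then $C^r(X)$ has a bounded $n$-filling.
\end{lemma}

\begin{proof}
Inductively set $H\sigma=x_0*(\sigma-Q\sigma-H\partial\sigma)$. Then $H$ is bounded and $\partial H+H\partial=1-Q$ in degrees less than $n$. So $p'+H\partial$ is a bounded $n$-filling.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $n\geq1$.
\begin{enumerate}
\item If $\fd X\le n$, then $\fd X\le n+1$.
\item The property $\fd X\le n$ is invariant under coarse equivalence.
\item If $\asdim X\le n$, then $\fd X\le n$.
\item If $G$ is a finitely generated group of cohomological dimension at most $n$, then $\fd G\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
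(1) By \eqref{eq:h}, $h\partial$ is a bounded $(n+1)$-filling.

(2) Let $f\colon X\to Y$ have coarse inverse $g$, and let $p$ be a bounded filling for $Y$ at a large enough scale. Apply Lemma~\ref{lem:transport} with $Q=gf$ and $p'=gpf$.

(3) Take a uniformly bounded cover of multiplicity at most $n+1$, and for each $x$ a member $A(x)$ containing the $r$-ball about $x$. Order the members and choose a point in each. The map $x\mapsto A(x)$ sends $C^r(X)$ to the oriented chains of the nerve, and the chosen points send these back to $C(X)$. The composition $Q$ is a bounded chain map that vanishes in degree $n+1$. Apply Lemma~\ref{lem:transport} with $p'=Q$.

(4) The complex $C(G)$ is a free $\mathbb ZG$-resolution of $\mathbb Z$, so $\partial C_n(G)$ is projective \cite[Lemma VIII.2.1]{Brown}. If $s$ is an equivariant section of $\partial$ over this module, then $s\partial$ is an $n$-filling. It is bounded on $C^r(G)$ because there are finitely many orbits of $n$-simplices of size at most $r$.
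\end{proof}

The rest of this section proves a converse to (3).

\begin{theorem}\label{thm:fd}
Suppose $X$ has finite asymptotic dimension and is coarsely equivalent to a space with a geodesic combing. If $\fd X\le n$, then $\asdim X\le n$.
\end{theorem}

A \emph{$k$-cochain at scale $r$} is a homomorphism $C_k^r(X)\to\mathbb R$. Its norm is the supremum of its absolute values on simplices. It is \emph{supported on $A$} if it vanishes on every simplex whose first vertex is not in $A$. For a function $\chi$ on $X$, put $(\chi\phi)(\sigma)=\chi(x_0)\phi(\sigma)$. We write $\{\phi\}$ for the fractional part of $\phi$, taken simplex by simplex.

We first round real cochains to integral ones. It is essential that the error does not depend on the scale.

\begin{proposition}[Rounding]\label{prop:round}
Suppose $X$ has a geodesic combing and $\fd X\le k$. For every $r\geq1$ there is $r'\ge r$ with the following property. Let $\beta$ be a $k$-cochain at scale $r'$, supported on $A$, with $\delta\beta$ integral. Then there is an integral $k$-cochain $\beta'$ at scale $r$, supported on $\N_{r'}(A)$, such that $\delta\beta'=\delta\beta$ and $\|\beta'-\beta\|\le k+2$ at scale $r$.
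\end{proposition}

\begin{proof}
Write $|x|=d(o,x)$. Let $P_t$ be the prism from $\gamma_t$ to $\gamma_{t+1}$ and let $J=\sum_tP_t$. This sum is finite on each simplex, and $\partial J+J\partial=1$ in positive degrees. Also $J$ sends $C^s$ into $C^{s^+}$, where $s^+=\kappa s+1$. If $z$ is a $k$-cocycle at scale $s^+$, then $z=\delta(zJ)$ at scale $s$. For a function $\chi$, the cocycle $z^\chi=\delta(\chi\cdot zJ)$ at scale $s$ therefore satisfies
\begin{gather}
z-z^\chi=\delta\bigl((1-\chi)\cdot zJ\bigr),\label{eq:cut1}\\
z^\chi(\sigma)=\bigl(\chi(x_1)-\chi(x_0)\bigr)\,zJ(x_1,\dots,x_k)+\chi(x_0)z(\sigma).\label{eq:cut2}
\end{gather}

Let $r_1=r^+$, and choose a $K_1$-bounded $k$-filling $p_1$ at scale $r_1$. Let $r_2=2K_1$ and $r_3=r_2^+$, and choose a $K_2$-bounded $k$-filling $p_2$ at scale $r_3$. Put
\[\Lambda=kK_1(6K_1+1),\qquad R=10K_2+3r\Lambda,\qquad r'=9R.\]
For $j\ge0$, let $B_j=\{x\in A: jR\le|x|<(j+1)R\}$. By \eqref{eq:h}, $\beta-\beta p_2$ is integral at scale $r_3$. Moreover, $\beta p_2=\sum_jz_j$, where $z_j=(1_{B_j}\beta)p_2$ is a cocycle at scale $r_3$ supported on $\N_{K_2}(B_j)$. We change each $z_j$ in three steps.

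First we move it into a thin shell. Let $\chi$ be the indicator function of $\{|x|\ge(j+3)R\}$, and let $u_j=z_j^\chi$ at scale $r_2$. By \eqref{eq:cut2}, $u_j$ is supported within $r_2$ of the level $(j+3)R$ of $|\cdot|$. By \eqref{eq:cut1}, $z_j-u_j=\delta w_j$ with $w_j=(1-\chi)\cdot z_jJ$. If $w_j$ is non-zero on a simplex with first vertex $x$, then $|x|<(j+3)R$ and some $\gamma_t(x)$ lies in $\N_{K_2}(B_j)$. As $d(x,\gamma_tx)=|x|-|\gamma_tx|$, the cochain $w_j$ is supported on $\N_{4R}(B_j)$.

Next we reduce modulo $\mathbb Z$. Let $v_j=\{u_j\}p_1$, a cocycle at scale $r_1$ of norm at most $K_1$. Since $u_j=u_jp_1$ by \eqref{eq:h}, the difference $u_j-v_j$ is integral. The cocycle $v_j$ is supported on $\N_{5R}(B_j)$, and within $3K_1$ of the level $(j+3)R$.

Finally we spread it out. Let $\psi(x)$ be $0$ for $|x|\le(j+4)R$, be $1$ for $|x|\ge(j+5)R$, and be affine in $|x|$ in between. Let $y_j=v_j^\psi$ at scale $r$. As in the first step, $v_j-y_j=\delta w_j'$ with $w'_j$ supported on $\N_{8R}(B_j)$. To estimate $y_j$, use \eqref{eq:cut2}. The second term vanishes. The first vanishes unless $|x_0|$ and $|x_1|$ are within $r$ of $[(j+4)R,(j+5)R]$. In that case, $v_jP_t(x_1,\dots,x_k)$ is non-zero only when $|t-(j+3)R|\le3K_1$, so $|v_jJ(x_1,\dots,x_k)|\le\Lambda$. Hence $\|y_j\|\le r\Lambda/R\le1/3$, and at most three of the $y_j$ are non-zero on any simplex.

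The sums $y=\sum_jy_j$ and $w=\sum_j(w_j+w_j')$ are finite on each simplex. We have shown that $\delta y=0$, that $\|y\|\le1$, and that $\beta-y-\delta w$ is integral at scale $r$. So $\beta'=\beta-y-\delta\{w\}$ has the required properties.
\end{proof}

The next lemma is a quantitative form of the Hopf extension theorem; compare \cite[Proposition 3.4]{Dra}. Let $\Delta\subset\mathbb R^{m+1}$ be the standard $m$-simplex and $\omega$ its fundamental cocycle. We measure distance in a simplicial complex by the $\ell^1$-norm of barycentric coordinates.

\begin{lemma}\label{lem:hopf}
For $m\ge2$ and $M\ge0$ there is $\eta>0$ with the following property. Let $N$ be a simplicial complex of dimension at most $m$, let $\lambda\colon N\to\Delta$ be simplicial, and let $\beta'$ be an integral simplicial cochain with $\delta\beta'=\lambda^*\omega$ and $\|\beta'\|\le M$. Then there is a map $\phi\colon N\to\partial\Delta$ such that:
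\begin{itemize}
\item $\phi=\lambda$ on each simplex that has no $(m-1)$-face on which $\beta'\ne0$;
\item $\|\phi(u)-\phi(u')\|_\infty<1/m$ whenever $\|u-u'\|_1\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Order the vertices of $N$. Let $\phi=\lambda$ on the $(m-2)$-skeleton. On each $(m-1)$-simplex $\tau$, alter $\lambda$ relative to $\partial\tau$ by the class $-\beta'(\tau)\in\pi_{m-1}(\partial\Delta)=\mathbb Z$. On the boundary of an $m$-simplex $\sigma$, the new map has degree $(\lambda^*\omega-\delta\beta')(\sigma)=0$, so it extends over $\sigma$. Where $\beta'$ vanishes on all faces we keep $\lambda$, which already maps into $\partial\Delta$.

We can make these choices depend only on the values of $\lambda$ and $\beta'$ on each ordered simplex. Only finitely many maps then occur, so they have a common modulus of continuity. If $\|u-u'\|_1\le\eta<1$, then the normalized coordinatewise minimum of $u$ and $u'$ lies in a face of both of their carriers and is within $\eta$ of each. This gives the second property for small $\eta$.
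\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fd}]
We may assume that $X$ has a geodesic combing. Suppose that $m=\asdim X>n$. Then $m\ge2$ and $\fd X\le m-1$. Given $L\geq 1$, we will build a uniformly bounded cover of multiplicity at most $m$ in which every $L$-ball lies in a member. This is a contradiction.

We first fix constants. Let $\eta$ be given by Lemma~\ref{lem:hopf} with $M=2m+2$. Choose a cover of multiplicity at most $m+1$ by sets of diameter at most some $D\geq1$, with nerve $N$, whose Lebesgue number is so large that the usual partition of unity $q\colon X\to N$ satisfies $\|q(x)-q(x')\|_1\le\eta$ when $d(x,x')\le L$. Choose a point in each member of the cover. This sends simplices of $N$ to simplices of $X$ of size at most $r=2D$. Let $r'$ be given by Proposition~\ref{prop:round} with $k=m-1$. Take a $K$-bounded $(m-1)$-filling at scale $r'$, with associated map $h$, and let $R=L+4(m+1)K(K+1)$.

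Partition $X$ into sets $A_0,\dots,A_m$, each the union of a uniformly bounded, $10R$-separated family. Let $e(x)$ be the $i$th vertex of $\Delta$ for $x\in A_i$. Let $f(x)\in\Delta$ have coordinates proportional to $\max\{0,R-d(x,A_i)\}$. Then $\|f(x)-f(x')\|_1\le2(m+1)d(x,x')/R$.

The determinant is a cocycle on $(m+1)$-tuples of points of $\Delta$, and has absolute value at most $1$. Let $c$ and $\bar c$ be its pullbacks to $X$ under $e$ and $f$, and let $\theta$ be its composition with the prism from $f$ to $e$. Then $c$ is integral, $\delta\theta=c-\bar c$, and $\|\theta\|\le m$. Subtracting one column from another shows that $|\bar c|\le2(m+1)s/R$ on simplices of size at most $s$. Both $\bar c$ and $\theta$ vanish on any simplex that misses some $\N_R(A_i)$, since the relevant matrices then have a zero row.

By \eqref{eq:h}, $\sigma-h\partial\sigma$ is a cycle, and hence a boundary, for $\sigma\in C_m^{r'}(X)$. Thus $\bar c=\delta(\bar ch)$ at scale $r'$. So $\beta=\theta+\bar ch$ satisfies $\delta\beta=c$ and $\|\beta\|\le m+1$, and it is supported on $\bigcap_i\N_{2R}(A_i)$. Proposition~\ref{prop:round} gives an integral cochain $\beta'$ at scale $r$ with $\delta\beta'=c$ and $\|\beta'\|\le M$, supported on $\bigcap_i\N_{3R}(A_i)$.

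Pull $\beta'$ back to $N$, and let $\lambda\colon N\to\Delta$ be induced by $e$. Lemma~\ref{lem:hopf} gives $\phi\colon N\to\partial\Delta$. Let $V_i$ be the set where the $i$th coordinate of $\phi q$ is positive. No point lies in all of the $V_i$. Some coordinate of $\phi q(x)$ is at least $1/m$, so the $L$-ball about $x$ lies in some $V_i$.

Suppose $x\in V_i$. Either the carrier of $q(x)$ has a face on which $\beta'\ne0$, or it has a vertex that $\lambda$ sends to the $i$th vertex of $\Delta$. In both cases $x\in\N_{4R}(A_i)$. Hence $V_i$ is the union of a uniformly bounded, $2R$-separated family. These families together form the required cover.
\end{proof}

\section{Removing Witnesses}\label{sec:remove}

We now show that filling dimension does not increase when witnesses are removed.

\begin{theorem}\label{thm:remove}
Let $\X'\subseteq\X$ be witness sets. If $\fd\M_\X\le n$, then $\fd\M_{\X'}\le n$.
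\end{theorem}

Partition $\X\setminus\X'$ by complexity and color, and remove the resulting finitely many classes in order of increasing complexity. When a class is removed, its members are minimal in the current witness set. It therefore suffices to treat the following case, which we assume until the theorem is proved:
\begin{center}
$\U=\X\setminus\X'$ consists of pairwise overlapping, $\sqsubset$-minimal elements of $\X$.
\end{center}
Write $d=d_\X$ and $d'=d_{\X'}$, so $d'\le d$. If $U\in\U$ and $U\sqsubset V$, then $V\in\X'$. By (P5), if $d'(x,y)\le r$, then fewer than $N(r)$ domains $U\in\U$ have $d_U(x,y)>E$.

\begin{definition}[Simple simplices]
For $s\ge2E$, a simplex of $\M$ is \emph{$s$-simple} if its $d'$-size is at most $s$, and its $d_U$-diameter exceeds $s$ for at most one $U\in\U$. These simplices span a subcomplex $D^s$ of $C(\M)$.
\end{definition}

We will subdivide arbitrary simplices into simple ones, and then construct a filling on $D^s$.

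\begin{proposition}[Subdivision]\label{prop:sd}
For every $r$ there are $s$ and a $d'$-bounded chain map $\sd\colon C^r(\M,d')\to D^s$, defined in degrees at most $n+1$, that is the identity on vertices.
\end{proposition}

\begin{proof}
We start with an edge $(x,y)$. Let $\U_0$ be the set of $U\in\U$ with $d_U(x,y)>2E$. For $U\in\U_0$, call a marking $z$ \emph{initial} if $d_U(z,x)\le2E$, \emph{final} if it is not initial and $d_U(z,y)\le 2E$, and \emph{central} otherwise.

No marking is central for two domains $U,V\in\U_0$. Indeed, (P1) and $d_V(x,y)>2E$ imply that $d_U(x,\partial V)\le E$ or $d_U(y,\partial V)\le E$. So a marking that is central for $U$ has $d_U(z,\partial V)>E$. If it were also central for $V$, then $d_V(z,\partial U)>E$, contradicting (P1).

Take a sequence from $x$ to $y$ as in (P4). Two of its terms span a $(2r+6E)$-simple edge if they are consecutive, or if they have the same type for every $U\in\U_0$. There are at most $3^{N(r)}$ combinations of types. Skipping over repetitions gives a path from $x$ to $y$ with at most $2\cdot3^{N(r)}$ simple edges, which we take as $\sd(x,y)$.

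Now let $k\ge2$, and suppose $\sd$ is defined in degrees less than $k$, with values in $D^s$. For a $k$-simplex $\sigma$, the cycle $\sd(\partial\sigma)$ has bounded norm. Its vertex set $Y$ has bounded cardinality and bounded $d'$-diameter. Here and below the bounds are independent of $\sigma$. The number of values $d_U(x,y)>E$ with $x,y\in Y$ and $U\in\U$ is thus bounded. By the pigeonhole principle there is a bounded $t\ge\max\{s,\diam_{d'}Y\}$ such that none of these values lies in $(t,2t]$.

For each $U\in\U$, the condition $d_U(x,y)\le t$ is then an equivalence relation $\sim_U$ on $Y$. The $t$-simple subsets of $Y$ are those on which at most one of these relations has more than one class. They form a simplicial complex $K(Y)$.

\begin{claim}
$K(Y)$ has no homology in positive degrees.
\end{claim}

\begin{proof}
For $U\ne U'$, the points with $d_U(x,\partial U')\le E$ are pairwise $\sim_U$-equivalent. By (P1), the other points are pairwise $\sim_{U'}$-equivalent. So $Y$ is the union of a $\sim_U$-class and a $\sim_{U'}$-class. This property passes to subsets, and we induct on $|Y|$.

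If every relation has one class, then $K(Y)$ is a simplex. Otherwise, choose $U$ and a $\sim_U$-class $A\ne Y$ with $|A|$ as small as possible. Suppose another relation $\sim_{U'}$ splits $A$. Write $Y=B\cup B'$, with $B$ a $\sim_U$-class and $B'$ a $\sim_{U'}$-class. Since $A\not\subseteq B'$, we have $A=B$. Any $\sim_{U'}$-class other than $B'$ is then a proper subset of $A$, contradicting minimality.

Fix $x\in A$, and let $Z$ be the set of $y$ with $y\sim_{U'}x$ for all $U'\ne U$. Then $Z$ is a simplex containing $A$. A simplex that contains $x$ either lies in $A$ or is split by $\sim_U$, and in both cases it lies in $Z$. So $K(Y)$ is the union of $K(Y\setminus\{x\})$ and the simplex $Z$, meeting in the possibly empty simplex $Z\setminus\{x\}$. The claim follows from the Mayer--Vietoris sequence.
\end{proof}

Hence $\sd(\partial\sigma)$ bounds a chain of $t$-simple simplices with vertices in $Y$. Up to relabelling, there are finitely many possibilities for the complex and the cycle. So this chain can be chosen with bounded norm, and we call it $\sd(\sigma)$. Increase $s$ to the bound on $t$ and continue.
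\end{proof}

To build a filling on $D^s$, we need notation for product regions. Fix a base marking $o$. For $U\in\U$, let
\[\rho_U(x)=\sup\{d_V(x,\partial U): V\in\X,\ V\text{ overlaps }U\text{ or }U\sqsubset V\}.\]
This function is $1$-Lipschitz for $d$. Let $t\mapsto c_t(x)$ follow a geodesic in $\C(U)$ from $\pi_U(o)$ to $\pi_U(x)$ at unit speed and then stop. Put $g_t(x)=[x,c_t(x)]$ as in (P3), and let $g_\infty(x)$ be the eventual value. We suppress $U$ from this notation.

As $U$ is minimal, every other element of $\X$ either is disjoint from $U$, and so lies in $\X'$, or appears in the definition of $\rho_U$. So (P3) and the hyperbolicity of $\C(U)$ give a constant $E_1$, independent of $U$, such that for $0\le t\le\infty$:
\begin{itemize}
\item[(G1)] $d(g_tx,g_ty)$ and $d(g_tx,g_{t+1}y)$ are at most $d(x,y)+E_1$;
\item[(G2)] $d(g_0x,g_0y)\le d'(x,y)+E_1$;
\item[(G3)] $d'(x,g_tx)$ and $d(x,g_\infty x)$ are at most $\rho_U(x)+E_1$;
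\item[(G4)] $\rho_U(g_tx)\le E_1$ and $d_U(o,g_tx)\ge\min\{t,d_U(o,x)\}-E_1$.
\end{itemize}

\begin{proposition}\label{prop:simplefill}
If $\fd(\M,d)\le n$, then $D^s$ has a $d'$-bounded $n$-filling.
\end{proposition}

\begin{proof}
All bounds in this proof are independent of $U\in\U$. Let $s_1=2s+E$ and $C=C^s(\M,d)$. Let $D^U$ be spanned by the simplices whose vertices satisfy $\rho_U\le s_1$ and whose $d_V$-diameter is at most $s$ for every $V\in\X\setminus\{U\}$. Both $C$ and $D^U$ are subcomplexes of $D^s$.

Suppose a simplex of $D^s$ is not in $C$. It has vertices $x,y$ with $d_U(x,y)>s\ge2E$ for a unique $U\in\U$. If $V\in\X$ overlaps $U$, then (P1) gives $d_V(x,\partial U)\le E$ or $d_V(y,\partial U)\le E$. If $U\sqsubset V$, then (P2) gives $d_V(x,\partial U)\le s+E$. So the simplex lies in $D^U$, and in no other $D^{U'}$. It therefore suffices to find $d'$-bounded fillings $q$ on $C$ and $q_U$ on $D^U$ that agree on $C\cap D^U$.

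\emph{A first filling near each product region.} Let $p$ be a $K$-bounded $n$-filling for $d$ at scale $s_2=s+s_1+E_1$. Put $T=K+E_1$ and $s_3=T+2K+s_1$, and let $p^*$ be a bounded $n$-filling for $d$ at scale $s_3+E_1$. Let $\widehat D^U\supseteq D^U$ be spanned by the simplices of $d'$-size at most $s_3$ whose vertices satisfy $\rho_U\le s_3$. If $\Pi$ is the prism from $g_0$ to the identity, then
\[a_U=p^*g_0+\Pi\partial\]
is an $n$-filling on $\widehat D^U$. It is well defined and $d'$-bounded by (G2) and (G3).

\emph{The filling $q$.} Define
\[R_U=\{x\in\M:\rho_U(x)\le T\text{ and }d_U(o,x)>T+E\}.\]
These sets are pairwise disjoint. Indeed, a point of $R_U\cap R_{U'}$ would force both $d_{U'}(o,\partial U)>E$ and $d_U(o,\partial U')>E$, contradicting (P1).

For an $n$-simplex $\sigma$ of $d$-size at most $2K$, let $\theta\sigma=a_U\sigma$ if the first vertex of $\sigma$ lies in $R_U$, and let $\theta\sigma=\sigma$ if it lies in none of these sets. Then $\theta$ is $d'$-bounded and $\partial\theta=\partial$. Hence $q=\theta p$ is a $d'$-bounded $n$-filling on $C$.

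\emph{The fillings $q_U$.} Fix $U$, and put $\epsilon=\theta-a_U$ on the $n$-simplices of $\widehat D^U$ with $d$-size at most $2K$. This map is $d'$-bounded, takes values in cycles, and vanishes on simplices whose first vertex is in $R_U$.

Let $P_t$ be the prism from $g_t$ to $g_{t+1}$, and let $P_\infty$ be the prism from $g_\infty$ to the identity. Then $J=\sum_{t<\infty}P_t+P_\infty$ satisfies $\partial J+J\partial=1-g_0$. By (G1) and (G3), $J$ sends $C\cap D^U$ into $C^{s_2}(\M,d)$. By (G4) and the choice of $s_3$, the map $\epsilon p$ is defined on all the $n$-chains to which we apply it below.

Let $\sigma$ be an $n$-simplex of $C\cap D^U$. The cone on $\sigma-p\sigma$ from the first vertex of $\sigma$ lies in $\widehat D^U$, so $a_Up\sigma=a_U\sigma$. Since $p\partial J\sigma=0$, we obtain
\begin{equation}\label{eq:agree}
q\sigma=a_U\sigma+\epsilon p\sigma=a_U\sigma+\epsilon pg_0\sigma+\epsilon pJ\partial\sigma.
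\end{equation}
For an $(n-1)$-simplex $\tau$ of $D^U$, let $\Theta\tau=\epsilon pJ\tau$ if $\tau\in C$, and let $\Theta\tau=0$ otherwise. Define
\[q_U=a_U+\epsilon pg_0+\Theta\partial\quad\text{on }D^U_n.\]
The middle term is defined by (G2). The last two terms take values in cycles and vanish on boundaries, so $q_U$ is an $n$-filling. By \eqref{eq:agree}, it agrees with $q$ on $C\cap D^U$.

It remains to show that $\Theta$ is $d'$-bounded. By (G3), $\Theta\tau$ lies at bounded $d'$-distance from $\tau$. The chain $J\tau$ can have arbitrarily large norm, but only boundedly many of its terms contribute. Suppose $t$ is finite and $P_t\tau\ne0$. Then some vertex of $\tau$ has $d_U(o,\cdot)\ge t$, so all of them have $d_U(o,\cdot)\ge t-s$. By (G4), every vertex $z$ of $pP_t\tau$ satisfies
\[\rho_U(z)\le T\quad\text{and}\quad d_U(o,z)\ge t-s-T.\]
If $t>2T+E+s$, these vertices lie in $R_U$, and so $\epsilon pP_t\tau=0$. Thus $\|\Theta\tau\|$ is bounded.
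\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Given $r$, take $\sd$ and $s$ from Proposition~\ref{prop:sd}, and a filling $\hat p$ on $D^s$ from Proposition~\ref{prop:simplefill}. Apply Lemma~\ref{lem:transport} in $(\M,d')$ with $Q=\sd$ and $p'=\hat p\circ\sd$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Let $n=\asdim\G(S)$. This is finite by Lemma~\ref{lem:graphs}, and positive because $\G(S)$ is connected and unbounded. Lemmas~\ref{lem:graphs} and~\ref{lem:basic} give $\fd\M_{\Wit(\G)}\le n$. By Theorem~\ref{thm:remove}, $\fd\G'(S)\le n$. By Lemma~\ref{lem:graphs}, Theorem~\ref{thm:fd} applies to $\G'(S)$, so $\asdim\G'(S)\le n$. The last statement holds because $\Wit(\C)\subseteq\Wit(\G)\subseteq\Wit(\PP)$.
\end{proof}

\begin{corollary}\label{cor:vcd}
The asymptotic dimension of $\PP(S)$ is at most the virtual cohomological dimension of $\mcg(S)$.
\end{corollary}

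\begin{proof}
Let $n$ be the virtual cohomological dimension. Lemma~\ref{lem:basic}, applied to a torsion-free subgroup of finite index, gives $\fd\M_\X\le n$ when $\X$ is the set of all domains. Theorem~\ref{thm:remove} gives $\fd\PP(S)\le n$, and Theorem~\ref{thm:fd} finishes the proof.
\end{proof}

\section{Fibers of the Capping Map}\label{sec:cap}

In this section, $\Sigma=S_{g,b}$ with $g\ge2$, and $S=S_{g,b+1}$. Capping one boundary component of $S$ with a disk induces a map $F\colon\PP(S)\to\PP(\Sigma)$, which sends adjacent vertices to equal or adjacent vertices. We prove the following.

\begin{theorem}\label{thm:cap}
$\asdim\PP(S)\le\asdim\PP(\Sigma)+1$.
\end{theorem}

Give $\Sigma$ a hyperbolic metric with geodesic boundary, and view its universal cover $\widetilde\Sigma$ as a convex subset of $\mathbb H^2$. Let $G\le\mcg(S)$ be the stabilizer of the capped component, which we regard as a marked point. By the Birman exact sequence, $G$ surjects onto $\mcg(\Sigma)$ with kernel $\pi_1(\Sigma)$. The conjugation action on this kernel gives an action of $G$ on the limit set of $\pi_1(\Sigma)$ that preserves the cyclic order.

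Realize a pants decomposition $P$ of $\Sigma$ by geodesics. A \emph{line} of $P$ is a component of the preimage of $P\cup\partial\Sigma$ in $\widetilde\Sigma$. In any pants decomposition of $S$, the pair of pants containing the marked point becomes an annulus after capping, and the lift of this annulus containing the base point determines a line. This identifies the vertices of $\PP(S)$, equivariantly under $G$, with pairs $[P,\ell]$ where $\ell$ is a line of $P$; see \cite[Section 7]{KLS}. We have $F[P,\ell]=P$.

\begin{definition}[Cells]
Cut each component of $\Sigma\setminus P$ along its seams into two hexagons. A lifted hexagon has alternate sides on three lines of $P$. The convex hull of these lines is a \emph{cell} of $P$. For a cell $c$, write $[c]=[P,\ell]$, where $\ell$ is any one of its three lines.
\end{definition}

Each cell is an ideal polygon containing its hexagon, so the cells of $P$ cover $\widetilde\Sigma$. The group $G$ permutes cells through its action on their ideal vertices. Whether two cells intersect depends only on the cyclic order of these vertices, so $G$ preserves intersection of cells.

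\begin{lemma}\label{lem:cells}
There is $C\geq1$ such that the following hold whenever $P$ and $P'$ are equal or adjacent.
\begin{enumerate}
\item If a cell $c$ of $P$ meets a cell $c'$ of $P'$, then $d([c],[c'])\le C$ for all choices of lines.
\item If $[P,\ell]$ and $[P',\ell']$ are adjacent, then there is a sequence of at most $C$ cells of $P$ or $P'$, with consecutive cells meeting, that starts with a cell of $P$ having $\ell$ as a line and ends with a cell of $P'$ having $\ell'$ as a line.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many orbits of pairs $(P,P')$, so for (1) we may fix the pair. Each cell of $P$ or $P'$ then lies in a uniform neighborhood of the union of its three lines, and these lines are at bounded distance from one another. If $c$ meets $c'$, some line of $c$ is at bounded distance from some line of $c'$. There are finitely many $\pi_1(\Sigma)$-orbits of pairs of lines at bounded distance, and (1) follows.

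For (2), such a sequence exists for each edge because a segment from $\ell$ to $\ell'$ meets finitely many hexagons. The bound follows since $G$ has finitely many orbits of edges.
\end{proof}

Fix $P_0\in\PP(\Sigma)$. Let $\Gamma$ be the graph whose vertices are the cells of $P_0$, with an edge between cells that meet. The map $f\colon\Gamma\to\PP(S)$ given by $f(c)=[c]$ is $C$-Lipschitz on vertices. For $x\in\widetilde\Sigma$, let $c(x)$ be a cell of $P_0$ containing $x$. The map $x\mapsto c(x)$ is coarsely Lipschitz, since a unit segment meets boundedly many hexagons.

Suppose $x$ lies in a cell $e$ of $P$, and $d(P,P_0)\le k$. Choose a cell containing $x$ for each vertex of a path from $P_0$ to $P$. Lemma~\ref{lem:cells}(1) gives
\begin{equation}\label{eq:section}
d\bigl([e],f(c(x))\bigr)\le C(k+1).
\end{equation}
In particular, the preimage under $F$ of any ball about $P_0$ lies in a bounded neighborhood of $f(\Gamma)$.

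\begin{proposition}\label{prop:fiber}
With the metric induced from $\PP(S)$, the set $f(\Gamma)$ has asymptotic dimension at most $1$.
\end{proposition}

\begin{proof}
For vertices $c,c'$ of $\Gamma$, choose $x\in c$ and $x'\in c'$. The hexagons met by the geodesic $[x,x']$ give a path $\alpha$ from $c$ to $c'$ in $\Gamma$, each of whose vertices meets $[x,x']$.

\begin{claim}\label{claim:tree}
$\Gamma$ is quasi-isometric to a tree.
\end{claim}

\begin{proof}
Let $e$ be a vertex of $\alpha$. The union of the cells in any path from $c$ to $c'$ is a connected set containing $x$ and $x'$. If it missed $e$, it would lie in one component of $\mathbb H^2\setminus e$. That component is a half-plane, so it would contain $[x,x']$, which is impossible. Thus $\alpha$ lies in the $1$-neighborhood of every path from $c$ to $c'$.

In particular, $\alpha$ lies in the $1$-neighborhood of a geodesic from $c$ to $c'$, and hence passes uniformly close to its midpoint. So every path from $c$ to $c'$ passes uniformly close to that midpoint. This is Manning's bottleneck criterion \cite[Theorem 4.6]{Manning}.
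\end{proof}

\begin{claim}\label{claim:hull}
If $d(f(c),f(c'))\le L$, then the diameter of $f(\alpha)$ is bounded in terms of $L$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:cells}(2) along a path from $f(c)$ to $f(c')$. This gives cells $c=e_0,\dots,e_k=c'$, with $k\le C(L+2)$, such that consecutive cells meet and belong to equal or adjacent pants decompositions. By Lemma~\ref{lem:cells}(1), $d([e_i],f(c))\le Ck$.

Cells are convex, so $x$ and $x'$ are joined by a concatenation of $k+1$ geodesic segments, each inside some $e_i$. By thinness of triangles in $\mathbb H^2$, every $y\in[x,x']$ is within $k$ of a point $y'$ in some $e_i$. Now $f(c(y))$ is close to $f(c(y'))$, which is close to $[e_i]$ by \eqref{eq:section}. Every vertex of $\alpha$ is equal or adjacent to some $c(y)$, so the claim follows.
\end{proof}

Compose $f$ with a quasi-isometry from a simplicial tree $\mathcal T$ to $\Gamma$. The resulting map $\varphi$ on the vertices of $\mathcal T$ is $\kappa$-Lipschitz for some $\kappa$, and has coarsely dense image in $f(\Gamma)$. A geodesic in a tree lies in every path with the same endpoints. So by Claim~\ref{claim:hull}, for each $L$ there is $R$ such that
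\begin{equation}\label{eq:hull}
d(\varphi(u),\varphi(v))\le L\quad\Longrightarrow\quad\diam\varphi([u,v])\le R.
\end{equation}

Choose a root of $\mathcal T$ and call it a \emph{cut} of generation $0$. The \emph{children} of a cut $u$ of generation $j$ are the first vertices $v$, along paths leading from $u$ away from the root, with $d(\varphi(u),\varphi(v))>R$. These are the cuts of generation $j+1$. Assign each vertex to the last cut on its path from the root. For a cut $u$ of generation $j$, the vertices assigned to children of $u$ form a \emph{block} of generation $j+1$. The vertices assigned to the root form the block of generation $0$.

The image of each block has diameter at most $4R+2\kappa$. A geodesic between distinct blocks whose generations have the same parity contains a cut together with one of its children. By \eqref{eq:hull}, the images of two such blocks are more than $L$ apart. So $\varphi(\mathcal T)$ is covered by two uniformly bounded, $L$-separated families.
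\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
By Proposition~\ref{prop:fiber} and \eqref{eq:section}, the preimage under $F$ of any ball has asymptotic dimension at most $1$. For a fixed radius, there are finitely many such preimages up to the action of $G$, so the bound is uniform. The Hurewicz theorem of Bell and Dranishnikov \cite[Theorem 1]{BD06} states that if a Lipschitz map from a geodesic space $X$ to $Y$ has preimages of $r$-balls of asymptotic dimension at most $k$ uniformly, for every $r$, then $\asdim X\le\asdim Y+k$. This gives the result.
\end{proof}

\section{The Dimension of Hierarchical Graphs}\label{sec:main}

The lower bound comes from the boundary of the curve graph. The next lemma is well known for proper spaces \cite[Theorem 10.1.2]{BS}. We include a proof because $\C(S)$ is not proper.

\begin{lemma}\label{lem:boundary}
If $X$ is a geodesic hyperbolic space with non-empty boundary $Z$, then $\asdim X\ge\dim Z+1$.
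\end{lemma}

\begin{proof}
Give $Z$ a visual metric. For $z\in Z$, choose a $(1,C)$-quasi-geodesic ray $\gamma_z$ from a base point to $z$, with $C$ independent of $z$. For $T>0$, define $f_T\colon Z\times[0,1]\to X$ by $f_T(z,t)=\gamma_z(T+tT)$. By hyperbolicity, there is $L$, independent of $T$, such that $f_T$ sends each ball of some radius $\eta_T>0$ into the $L$-ball about the image of its center. Also, for each $D$, the diameters of preimages of sets of diameter at most $D$ tend uniformly to $0$ as $T\to\infty$.

Suppose $\asdim X\le k$. Take a uniformly bounded cover of $X$ of multiplicity at most $k+1$ in which every $L$-ball lies in a member. The interiors of the preimages under $f_T$ form an open cover of $Z\times[0,1]$ with multiplicity at most $k+1$ and positive Lebesgue number. The mesh tends to $0$ as $T\to\infty$, so along a subsequence each cover refines the previous one. This implies $\dim(Z\times[0,1])\le k$ \cite[Theorem 4.2.3]{Eng}. Finally, $\dim(Z\times[0,1])=\dim Z+1$ \cite{Morita}.
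\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:mono}, it suffices to bound $\asdim\C(S)$ from below and $\asdim\PP(S)$ from above.

If $\xi(S)=1$, then $\asdim\C(S)\ge1$ because $\C(S)$ is connected and unbounded. If $\xi(S)\ge2$, the boundary of $\C(S)$ is the space of ending laminations \cite{Kla}, which has dimension at least $3g-4+b$ \cite{Gabai}. So Lemma~\ref{lem:boundary} gives $\asdim\C(S)\ge3g-3+b$.

Harer showed that the virtual cohomological dimension of $\mcg(S)$ is $3g-3+b$ when $g\le1$, and is $4g-5$ when $g\ge2$ and $b=0$ \cite{Harer}. Corollary~\ref{cor:vcd} gives the upper bound in these cases. For $g\ge2$ and $b\geq1$, we apply Theorem~\ref{thm:cap} $b$ times to obtain
\[\asdim\PP(S_{g,b})\le\asdim\PP(S_{g,0})+b\le4g-5+b.\]
When $g=2$, this equals the lower bound. The graph $\sep(S)$ is hierarchical by \cite{RV1}, and the statement about the Weil--Petersson metric follows from \cite{Brock}.
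\end{proof}

\end{document}
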